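# The $C^r$ closing lemma is false for $r\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed manifold of sufficiently large dimension we construct an open set $U$ and a nonempty $C^3$-open set of diffeomorphisms, each of which has a minimal set in $U$ and no periodic point in $U$. This answers Smale's tenth problem in the negative. It also shows that Pugh's general density theorem and Mañé's ergodic closing lemma fail in the $C^r$ topology for $3\le r\le\infty$.

## 1. Introduction

The $C^r$ closing problem asks whether a nonwandering point of a diffeomorphism of a closed manifold can be made periodic by a $C^r$-small perturbation. For $r=1$ this is a theorem of Pugh [P]. Mañé's ergodic closing lemma [M] adds that the new periodic orbits can approximate any ergodic measure. The problem for higher $r$ is the tenth on Smale's list [S]; see [I] for a recent survey.

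The known positive results in high regularity need extra structure:

- $C^\infty$ closing holds for three-dimensional Reeb flows (Irie) and for area-preserving surface maps (Asaoka–Irie, Cristofaro-Gardiner–Prasad–Zhang, Edtmair–Hutchings); see [I].
- Gan and Shi [GS] proved $C^r$ closing for partially hyperbolic diffeomorphisms with one-dimensional center.
- Çineli, Seyfaddini and Tanny [CST] obtained $C^\infty$ results of Mañé type near heavy invariant Lagrangians. They asked whether a prescribed ergodic measure there can be approximated.

The known negative results either lose compactness or restrict the perturbations. Gutierrez's example [Gu] is a flow on a punctured torus, and Herman's [H] allows only Hamiltonian perturbations. We show that the unrestricted statement is false, and robustly so.

**Theorem 1.** There is an integer $m_0$ with the following property. Every closed manifold $M$ of dimension at least $m_0$ carries a $C^\infty$ diffeomorphism $\Phi$ isotopic to the identity, an open set $U\subset M$, and a neighborhood $\mathcal U$ of $\Phi$ in $\mathrm{Diff}^3(M)$, such that every element of $\mathcal U$ has a nonempty compact invariant set in $U$ and no periodic point in $U$.

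A nonempty compact invariant set contains recurrent points and supports an ergodic measure. Hence:

**Corollary 2.** Let $\dim M\ge m_0$ and $3\le r\le\infty$.

1. The $C^r$ closing lemma fails on $M$, even for recurrent points. By suspension, it fails for vector fields on $M\times S^1$.
2. On a nonempty open subset of $\mathrm{Diff}^r(M)$, periodic points are not dense in the nonwandering set.
3. Every map in this open set has an ergodic measure that is not a limit of periodic measures of $C^r$-nearby maps.

In particular, in high dimensions the approximating orbits asked for in [CST] cannot always be found inside the Lagrangian. We do not treat $r=2$, low dimensions, or conservative perturbations.

**Outline.** The example is a skew product over a horseshoe, with affine maps and inversions as fiber maps. The fiber dynamics runs a program that simulates the same system at a smaller scale (§4). The simulation cancels the dangerous part of any perturbation to first order (§3), so every nearby system can be renormalized forever (§5). The program also forces every orbit to take part in the simulation (§6). A periodic orbit would therefore yield periodic orbits of smaller and smaller period.

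Self-simulation through Kleene's recursion theorem is borrowed from Gács [Ga] and Durand–Romashchenko–Shen [DRS]. Cancelling a systematic error by conjugation is the idea of dynamical decoupling [VKL], and formula (1) below is Fox's free calculus. The passage from skew products to open sets of diffeomorphisms follows Gorodetski–Ilyashenko [GI].

## 2. Systems and simulations

### Letters

We name the coordinates of $\mathbb R^d$ as follows:

- work coordinates $x,y$, an alarm $z$, buffers $y_1,y_2$, and two *starred* coordinates $x^*,z^*$;
- sixteen *address* coordinates, in four blocks of four;
- finitely many *counters*, whose number is fixed in §4.

All coordinates except $x^*,z^*$ are called *safe*. We use the sup norm.

For each coordinate $t$ the *simple letters* are
$$F_t:t\mapsto -t,\qquad T_t^{\pm1}:t\mapsto t\pm1,\qquad D_{k,t}^{\pm1}:t\mapsto k^{\pm1}t\ \ (k=2,3),\qquad S_t:t\mapsto 1/t.$$
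The letter $S_t$ is defined only for $t>0$. The remaining letters are:

- the shear $E:y\mapsto y+x$;
- the transpositions $\pi_t=(x\ t)$;
- the permutation $\ell=(x^*\,y_1)(z^*\,y_2)$.

Words are read from left to right. We write $f_w$ for the map of a word $w$ and $\bar w$ for the inverse word, with $\bar E=F_xEF_x$. Conjugating $S_tS_t$ by an affine word gives a *test*: the identity map, restricted to a half-line in $t$. Two such tests give an interval test.

A *system* is a finite directed graph whose edges are labelled by letters. The edge $e$ runs from $e^-$ to $e^+$ and acts by $f_e$. An *orbit* is a bi-infinite path $(e_i)$ together with points satisfying $p_{i+1}=f_{e_i}(p_i)$.

Let $n\ge1$ be a parameter. Let $B_c$ be the box in which the counters lie in $[-c,cn]$ and the other coordinates lie in $[-c,c]$. A step $p\mapsto f_e(p)$ is *$c$-tame* if both points lie in $B_c$.

### Simulations

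Fix $c\ge100$. A *simulation* of $\mathcal S$ by $\mathcal S'$ assigns to each vertex $\nu$ of $\mathcal S$ a vertex of $\mathcal S'$ and a vector $o_\nu$ in the address coordinates. It assigns to each edge $e$ a path $\sigma(e)$ between the corresponding vertices. We require:

- **(S1)** $f_{\sigma(e)}(p+o_{e^-})=f_e(p)+o_{e^+}$ wherever the left side is defined.
- **(S2)** Every orbit of $\mathcal S'$ arises in a unique way from an orbit of $\mathcal S$.
- **(S3)** Every $c$-tame step becomes a sequence of $c'$-tame steps, with $c'$ independent of $n$.

Simulations compose, if each is built for the constant $c'$ of the previous one. We use three constructions. In them $L$ is an even integer much larger than $c$.

**Substitution.** Replace an edge by a word with the same map, with no larger domain, and satisfying (S3).

**Sharing.** Take several edges with the same label $a$, and distinct integers $k_i$. Let $r$ be an address coordinate not moved by $a$. If $a=E$ we also allow $r=y$. Replace the $i$-th edge by the following path:

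1. Test $|r|<L/10$, and also $|x|<L/10$ if $r=y$.
2. Add $k_iL$ to $r$.
3. Traverse one edge labelled $a$, common to all $i$.
4. Subtract $k_iL$ from $r$ and test $|r|<L/4$.

The tests force the exit to match the entrance, which gives (S2).

**Indexing.** Number the vertices of $\mathcal S$ and fix a block $(r_1,\dots,r_4)$. Here a zero test means $|r_i|<L/4$.

An *option* for $\tau\in(L\mathbb Z)^3$ acts on $r=(r_1,r_2,r_3)$. It consists of a vertex with two loops
$$\mathsf A:(r,r_4)\mapsto(r+\tau/2,\ r_4+2L),\qquad \mathsf B:(r,r_4)\mapsto(-r,\ r_4+3L),$$
each containing the test $|r_4|<6L$. One enters through a zero test of $r_4$. One leaves by subtracting $5L$ from $r_4$, zero-testing it, and applying $r\mapsto\tau/2-r$. The only possible passages are $\mathsf{AB}$ and $\mathsf{BA}$. The first adds $\tau$ to $r$, and the second does nothing. *Both use the same edges.*

A *selection* among $\tau_1,\dots,\tau_k\in(L\mathbb Z)^2$ zero-tests $r_3$, offers the options $(\tau_i,L)$ in turn, subtracts $L$ from $r_3$, and zero-tests $r_3$ again. It adds exactly one $\tau_i$ to $(r_1,r_2)$, and the multiset of edges used is independent of $i$.

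The system $\mathcal S'$ has a hub and, for each label $a$ of $\mathcal S$, the following circuit from the hub to itself:

1. Zero-test $r_2$. Select among the vectors $(-Le^-,Le^+)$ with $e$ labelled $a$. Zero-test $r_1$.
2. Apply $a$ if it moves $r_1$.
3. Zero-test $r_1$. Select among the vectors $(L\nu,-L\nu)$ with $\nu$ a vertex. Zero-test $r_2$.
4. Apply $a$ if it does not move $r_1$.

The vector $o_\nu$ has $r_1=L\nu$ and all other coordinates zero. The tests force $\nu=e^+$ in step 3, and force the next selected edge to start at $e^+$. So this is a simulation.

### Errors

An *error* assigns a vector field $v_e$ to each edge. It represents the perturbation $f_e\circ(\mathrm{id}+v_e)$. Its first-order effect on paths is given by
$$v_{ww'}=v_w+f_w^*v_{w'}.\tag{1}$$
Under a simulation, an error on $\mathcal S'$ thus induces one on $\mathcal S$. A *coboundary* is an error of the form $v_e=f_e^*h_{e^+}-h_{e^-}$. Coboundaries induce coboundaries.

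Indexing has the following key property.

> **(I)** Suppose the fields $v_e$ neither depend on the indexing block nor have components along it. Then the induced error on an edge with a simple label depends only on that label.

Indeed, all the auxiliary letters act trivially on such fields, and the multisets of edges before and after $a$ depend only on $a$.

## 3. Error correction

### An algebraic lemma

Put $\mathcal O=\mathbb Z[1/6]$. We consider two settings.

**(a)** The letters are the simple letters in one coordinate $t$. They act by pullback on the $\mathcal O$-module $V$ with basis $\partial_t,\ t\partial_t,\ t^2\partial_t$. A *frame* is a word in $T,S,D_2^{\pm1},D_3^{\pm1}$. A *relator* is a word that is defined and equal to the identity on $t>0$.

**(b)** The letters are the affine simple letters in $x$ and $y$. They act through their linear parts on the rank-one module $V$ generated by one of
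$$y^2\partial_x,\quad xy\,\partial_x,\quad x^2\partial_y,\quad xy\,\partial_y,\quad y\,\partial_x,\quad x\,\partial_y.\tag{2}$$
Every word is a frame, and a relator is a word equal to the identity.

A finite family of frames is *null* if $\sum f_\gamma^*=0$ on $V$.

**Lemma 3.** In both settings:

1. Every element of $\mathrm{End}_{\mathcal O}V$ is a sum of operators $f_\gamma^*$ with $\gamma$ a frame. There are null families of consecutive sizes, both containing the empty word.
2. There are relators $\kappa_a$ and a linear map $v\mapsto h\in V$ such that $v_{\kappa_aa}=f_a^*h-h$ for every letter $a$ and every assignment $v$ of elements of $V$ to the letters. In (a), $h$ depends only on $v_T$ and $v_{D_2}$.

*Proof.* We use twice the following fact: an additive submonoid of $\mathbb Q^k$ whose closed convex cone is a linear subspace is a group. Indeed, the convex cone itself is then that subspace. By rationality, each element has a negative integer multiple in the monoid, and so its negative lies in the monoid too.

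(1) In (b) the operators include $-1$, $1/2$ and $1/3$, so their sums fill $\mathcal O$. In (a),
$$D_k^*=\mathrm{diag}(k^{-1},1,k),\qquad T^*=\begin{pmatrix}1&1&1\\0&1&2\\0&0&1\end{pmatrix},\qquad S^*=-\begin{pmatrix}0&0&1\\0&1&0\\1&0&0\end{pmatrix}.$$
The elements $D_k^*+(D_k^*)^{-1}-2$ generate $\mathcal O\,\mathrm{diag}(1,0,1)$. Multiplying by $D_2^*-2$ gives $\mathcal Oe_{11}$, and then we get $\mathcal Oe_{33}$ and $e_{22}$. Using $T^*$ and $S^*$ we get $\mathcal Oe_{12}$, $\mathcal Oe_{23}$ and $\mathcal Oe_{31}$. So the frames generate the ring $M_3(\mathcal O)$.

The closed convex cone $\mathcal P$ of the frames is closed under multiplication. It contains $e_{11}$, $e_{33}$ and $e_{11}T^*e_{33}S^*=-e_{11}$. Thus $\mathcal P\cap-\mathcal P$ is a nonzero two-sided ideal, and $\mathcal P=M_3(\mathbb R)$. Hence the sums of frames form a group, which must be $M_3(\mathcal O)$.

In particular, in both settings every frame belongs to a null family. Suppose a prime $p$ divided the sizes of all null families. Then counting terms would define a unital ring homomorphism $\mathrm{End}\,V\to\mathbb Z/p$. A $3\times3$ matrix ring has no such homomorphism. In (b), the frame acting by $-1$ forces $p=2$, which is invertible in $\mathcal O$. So the sizes have greatest common divisor one, and unions of null families give consecutive sizes.

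(2) Let $\mathcal N$ be the additive monoid of linear maps $v\mapsto v_\kappa$, with $\kappa$ a relator. For a frame $\gamma$,
$$v_{\gamma\kappa^k\bar\gamma}=kf_\gamma^*v_\kappa+v_{\gamma\bar\gamma}.\tag{3}$$
Letting $k\to\infty$ shows that the closed cone of $\mathcal N$ is invariant under frames. By (1) it is a subspace. So $\mathcal N$ is a group, and by (3) it is an $\mathrm{End}\,V$-module.

The quotient of the module of all linear maps $v\mapsto V$ by $\mathcal N$ therefore has the form $V\otimes\mathcal M$ for an $\mathcal O$-module $\mathcal M$. We compute in this quotient. There, two words with the same map (on $t>0$ in case (a)) have the same error. It suffices to show that all errors vanish after subtracting a coboundary.

In (a), write $D=D_2$. A choice of $h$, linear in $v_D$ and $v_T$, makes $v_D=(0,\lambda,0)$ and $v_T=(0,\alpha,\beta)$. The relation $TD=DTT$ reads
$$(\lambda,\ \alpha+\lambda,\ \beta)=\big(\tfrac12(\alpha+\beta),\ \lambda+2\alpha+2\beta,\ 4\beta\big).$$
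Hence $\beta=\alpha=\lambda=0$.

Let $\Delta$ be multiplication by $k\in\{-1,3\}$. Commutation with $D$ gives $v_\Delta=(0,\mu,0)$, and $T\Delta=\Delta T^k$ gives $\mu=0$. Similarly $DS=SD^{-1}$ gives $v_S=(0,\mu,0)$. The relation $STS=TSFT$ then reads $(0,0,-\mu)=(\mu,\mu,0)$, so $v_S=0$. The inverse letters are handled by the relators $a\bar a$.

In (b), let $\chi$ be the character of $V$, and take a flip $F$ with $\chi(F)=-1$. Choose $h$ so that $v_F=0$. Commutation with $F$ gives $v_\Delta=0$ for all diagonal linear words $\Delta$. If $\Delta$ multiplies the coordinate of a translation $T$ by an integer $k$, then $T\Delta=\Delta T^k$ gives $v_T=k\chi(\Delta)v_T$. For each monomial in (2) and each of $T_x,T_y$, one can choose $\Delta$ with $k\chi(\Delta)\in\{-1,4\}$. So $v_T=0$. ∎

**Tameness.** In (a) we need these words on $t\ge-c$. We conjugate the nonempty frames by $T^{c+1}$, which preserves conclusion (1). We take the relators in the form $\gamma\kappa\bar\gamma$ with $\gamma=T^{c+2}ST$. This is possible by (3), since these errors still range over all of $\mathcal N$. The inner relator $\kappa$ then acts only on $[1,2]$, so (S3) holds.

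**Parameters.** Now let the errors depend on the remaining coordinates as parameters, but on the edge only through its label. Lemma 3 holds with $h$ depending on the parameters. After subtracting the coboundary of $h$, frames spelled with the words $\kappa_aa$ have no error.

Suppose a letter $a$ acts only on the parameters. Take null families $\gamma_0,\dots,\gamma_k$ and $\gamma'_1,\dots,\gamma'_k$. The word
$$(\gamma_0a\bar\gamma_0)(\gamma_1'\bar a\bar\gamma_1')(\gamma_1a\bar\gamma_1)\cdots(\gamma_k'\bar a\bar\gamma_k')(\gamma_ka\bar\gamma_k)\tag{4}$$
has map $f_a$ and error $\sum f_{\gamma_i}^*v_a+f_a^*\sum f_{\gamma_i'}^*v_{\bar a}=0$. We call $\kappa_aa$ and (4) the *corrected words*.

### Admissible errors

Let $J\supset\{x,y\}$ be a set of coordinates. Define three spaces of rational vector fields.

- $W_J$ consists of the fields $\sum_{t\in J}v_t\partial_t$ that depend only on the coordinates in $J$, and for which each $v_t$ is a polynomial of degree at most 2 in $t$.
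- $W_J^\circ\subset W_J$ requires $v_x$ and $v_y$ to be polynomials of total degree at most 2 in $(x,y)$.
- $W_J^\bullet\subset W_J^\circ$ requires $v_x$ to be independent of $y$, and $v_y$ to be independent of $x$.

Call a simple letter *ordinary* unless it is $S_x$ or $S_y$. All simple letters preserve $W_J$ and $W_J^\bullet$. Ordinary letters and $E$ preserve $W_J^\circ$.

An error is *admissible* if it is a sum of *pieces* $u^J$, with $|J|=5$, such that:

- $u_e^J\in W_J^\circ$ if the label of $e$ is ordinary or is $E$;
- $u_e^J\in W_J$ if the label is $S_x$ or $S_y$;
- $u_e^J\in W_{J'}$ if the label is a permutation, where $J'$ is $J$ together with the coordinates it moves.

In a chain of simulations we call the simulated system *outer*. The chain is built from the outside in, and errors are transported from the inside out. The next two lemmas assume that all other edges have zero error.

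**Lemma 4.** An edge labelled by a permutation $\pi$ can be simulated using simple letters and one edge labelled $\pi$, so that every admissible error on that one edge induces zero.

*Proof.* Fix a piece. Taking products of null families over the coordinates of $J'$ gives families that annihilate $W_{J'}$. Their sizes can be chosen coprime, and hence, after taking unions, consecutive.

For such a product frame $\gamma$, let $\gamma^\pi$ be $\gamma$ with its coordinates renamed by $\pi$. The word $\gamma\pi\overline{\gamma^\pi}$ has map $\pi$ and error $f_\gamma^*u$. Alternate these words between the two families as in (4), starting with the empty frame. Since $\pi$ is an involution, the result has map $\pi$ and error zero.

Share all occurrences of $\pi$, using $k_i=0,1,2,\dots$ and an address coordinate outside $J'$. They then have the same error $u$ in this piece, so the piece is killed. The other pieces stay in their spaces. Repeat for every $J$. ∎

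**Lemma 5.** The same conclusion holds for an edge labelled $E$.

*Proof.* For each $J$ and each $t\in J\setminus\{x,y\}$, use (4) with $a=E$ and frames in $t$, and share through an address coordinate outside $J$. This kills the $t$-component of that piece. What remains is a field $u$ in the $(x,y)$-plane, polynomial of degree at most 2, with the other coordinates as parameters. From now on only $x$ and $y$ move.

First suppose that all occurrences of $E$ have the same error $u$. Conjugation by the homothety of ratio $\lambda$ multiplies the degree $k$ part of $u$ by $\lambda^{k-1}$. In $E\bar EE\bar EE$, conjugate the three copies of $E$ with ratios $2,-1,-1$ and the two copies of $\bar E$ with ratios $1,-1$. This kills the quadratic part. Repeating with $1/2$ in place of $2$ kills the constant part. So we may assume
$$u=(u_{11}x+u_{12}y)\partial_x+(u_{21}x+u_{22}y)\partial_y.$$

Let $\mathcal N'$ be the set of linear maps from such $u$ to $W_{\{x,y\}}$ that are realized, on every bounded box, as the error of some word equal to the identity. It is a group: to negate an error, conjugate by the other members of a null family containing the empty word. It is invariant under affine frames. It is also invariant under pullback by $E$ on linear fields, as one sees by comparing $E\kappa\bar E$ with $E\bar E$.

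Compare $T_xET_x^{-1}T_y^{-1}\bar E$ and $T_yET_y^{-1}\bar E$ with $E\bar E$. This shows that $\mathcal N'$ contains $u_{11}\partial_x+u_{21}\partial_y$ and $u_{12}\partial_x+u_{22}\partial_y$. Dilations separate the components. Lemma 3(1) then gives $u_{11}x\partial_x$, $u_{22}y\partial_y$ and $u_{21}y\partial_y$. Pulling the last one back by $E$ gives $u_{21}x\partial_y$.

Finally, the error of $D_{2,x}ED_{2,x}^{-1}\bar E\bar E$ is linear, with $y\partial_x$-coefficient $-\frac32u_{12}$. The combinations of dilations that gave $\mathcal Oe_{11}$ in Lemma 3 extract $u_{12}y\partial_x$ from it. Hence $-u\in\mathcal N'$, and some word has map $E$ and error zero.

It remains to arrange that the occurrences of $E$ in this word have equal errors. Replace each by $E\bar EE\bar EE\bar EE$, and share all the new occurrences through $r=y$. An occurrence with integer $k$ has error $u(x,y+kL)$, which is quadratic in $k$. In each group of seven, give the copies of $E$ the integers $i,-i,j,-j$, and the copies of $\bar E$ the integers $k,l,-k-l$. The error of the group has degree at most 2, and depends only on $i^2+j^2$ and $k^2+kl+l^2$. Choose rational points on the conics $i^2+j^2=1$ and $k^2+kl+l^2=1$ and clear denominators. This gives arbitrarily many groups with the same error and with all integers distinct. ∎

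**Proposition 6.** Every system $\mathcal S_1$ is simulated by a system $\mathcal S$ with the following properties.

1. Every admissible error $u$ on $\mathcal S$ induces the sum of a coboundary of fields $h_\nu$ and an admissible error supported on the $\ell$-edges.
2. We have $\|h_\nu\|_{C^4(B_c)}\le Cn^b\|u\|$. Here $\|u\|$ is the sum of the $C^4$ norms of the pieces at the $c'$-tame points, and $C,b$ are independent of $n$.
3. The path $\sigma(e)$ contains only simple letters and the label of $e$. If the label is $\ell$, it occurs exactly once, and the parts before and after it act as translations of address coordinates.

*Proof.* In stages 1–3 below we treat each $J$ in turn. Each operation is a substitution by corrected words, with an indexing immediately inside it that uses a block disjoint from $J$. Such a block exists because $J$ contains at most three address coordinates. By (I), the piece $u^J$ then depends only on labels, so the corrected words apply. The other pieces stay in the spaces they have already reached. We subtract coboundaries as we go. The stages, from the inside out, are as follows.

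*Stage 1.* Move the errors of ordinary letters from $W_J^\circ$ into $W_J^\bullet$ by removing the monomials (2) one at a time, in the order listed. The intermediate spaces are invariant under ordinary letters, and each successive quotient is setting (b) with parameters. We substitute only for ordinary letters, and their corrected words contain only ordinary letters. The field $h$ lies in $W_J^\circ$, so the errors of the other letters remain admissible.

*Stage 2.* Use setting (a) for $t=x$ and then for $t=y$, substituting only for $S_x$ and $S_y$. The field $h$ depends only on errors of ordinary letters, so it lies in $W_J^\bullet$. Afterwards all simple letters have errors in $W_J^\bullet$.

*Stage 3.* Use setting (a) for each $t\in J$, substituting for all simple letters. Their errors become zero. The fields $h$ lie in $W_J^\bullet$, so the remaining errors are still admissible.

*Stage 4.* Apply Lemma 4 to the edges labelled $\pi_t$, and Lemma 5 to the edges labelled $E$.

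This proves (1) and (3). For (2), each induced error is a sum of boundedly many pullbacks along tame paths, and each $h$ is a fixed linear combination of polynomial coefficients of such errors. ∎

All these constructions are effective, since the required words can be found by search.

## 4. A system that simulates itself

Let $q\ge2$ be an absolute constant, to be fixed in §5. Let $\mathbf p$ be a counter program with no input. We describe a system $\mathcal S_0$ that contains $\mathbf p$ as a subroutine.

If $\mathbf p$ runs for $k$ steps, put
$$n=2^k,\qquad \Lambda=n^q.$$
The output of $\mathbf p$ is read as the description of a system $\mathcal S$ and of a word called CHECK. The program $\mathbf p$ is rerun whenever these data are needed.

### Counters

A counter holds a nonnegative integer plus a small *deviation*. The deviation of any other coordinate is its value. Programs use $T^{\pm1}$, the zero test $|t|<1/4$, and the nonzero test $t>3/4$. These operations do not change deviations. A fixed number of counters suffices for all computations [Mi], and $q$ more allow $q$ nested loops of length $n$. This fixes $d$.

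Every computation is timed: each of its instructions increments a spare counter, which is cleared afterwards. The only other loops are for-loops, nested to bounded depth, whose bodies do not change their own loop counters. Consequently, from *any* state, a run bounded by $\Lambda$ reaches the start vertex within a time polynomial in $\Lambda$, or else stops.

Between subroutines all counters hold zero except one, called $s$, which holds a vertex of $\mathcal S$.

### The word CHECK

Given $K$, choose a positive integer $c_*$ so that
$$\phi_0(t)=\frac{c_*t^{2K}}{\prod_{i=1}^{K+1}(i^2-t^2)}=\sum_{i=1}^{K+1}c_i\Big(\frac1{i-t}+\frac1{i+t}\Big)$$
has integer coefficients $c_i$ and satisfies $\phi_0(1/2)>3$. On $(-1,1)$ this function is even, nonnegative, and increasing in $|t|$. Let $\rho<10^{-3}(1+\sum|c_i|)^{-1}$ be a power of 2, and put $\phi(x)=\rho\,\phi_0(x/\rho)$. CHECK is a word for
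$$\Gamma:z\mapsto z+\phi(x),\qquad\text{with domain }|x|<\rho.$$

To spell it, let $N=T_xS_xF_xT_x$, which is the map $x\mapsto x/(1+x)$ on $x>-1$. First exchange $y$ and $z$. Then, for each $i$ and each sign, do the following:

1. Map $x$ to $1/(1\pm x/\rho)$.
2. Apply $N^{i-1}$ and multiply by $\rho$.
3. Apply $E^{c_i}$.
4. Undo the operations on $x$.

Finally exchange $y$ and $z$ again. All steps are $100$-tame when $|x|\le0.6\rho$ and all deviations are at most $20\rho$.

### Rounds

Let $X_t$ be the following routine, which exchanges the deviations of $x$ and $t$.

- $X_x$ is empty.
- $X_z$ is CHECK, then $\pi_z$, then CHECK.
- For a counter $t$, it is $\pi_t$, preceded and followed by zero tests of $t$. If $t=s$, the integer in $s$ is parked in another counter meanwhile.
- Otherwise $X_t=\pi_t$.

Put $\Pi=(x\ x^*)(z\ z^*)$. A *round* runs from the start vertex back to it. All rounds begin with the same edge and end with the same edge. A round has four parts.

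**1. Choice.** Zero-test the counters other than $s$. Choose an edge $e$ of $\mathcal S$ nondeterministically, with one computation for each edge. Stop unless $s$ holds $e^-$. Replace it by $e^+$.

**2. Inspection.** For each safe $t\ne x$, run $X_t$, CHECK, $X_t$.

**3. Probe.** Apply $\ell$, and undo it by transpositions.

**4. Operation.** Apply $\Pi f_e\Pi$ to the deviations at scale $1/\Lambda$, as follows.

- For a transposition $(x^*\,t)$, run $X_{x^*}X_tX_{x^*}$.
- For $(x\ y_1)(z\ y_2)$, run $X_{y_1}X_{y_2}X_zX_{y_2}$.
- For the shear, run $X_{x^*}EX_{x^*}$.
- For a simple letter in $t$, run $X_t$, operate on $x$, and run $X_t$.

In the last case, flips and dilations are applied directly.

For a translation, let $G$ be the routine that halves $y$ exactly $qk$ times, adds $y$ to $x$, and doubles $y$ exactly $qk$ times. Then $T_yGT_y^{-1}G^{-1}$ adds $1/\Lambda$ to $x$, and its inverse subtracts $1/\Lambda$.

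For an inversion, apply $N^\Lambda$, subtract $1/\Lambda$, apply $N^\Lambda$, and flip. Each *sweep* $N^\Lambda$ is preceded and followed by CHECK. In the coordinate $\xi=\Lambda x$ this is
$$\xi\mapsto\frac{\xi}{1+\xi}\mapsto\frac{-1}{1+\xi}\mapsto-\frac1\xi\mapsto\frac1\xi.\tag{5}$$
Both sweeps avoid their poles exactly when $\xi>0$.

### The guard

Apply Lemma 4 to the probe edge, with $c=100$. The resulting path crosses a single $\ell$-edge many times. The first crossing is the only one at which all the sharing integers vanish, and all frames are trivial there.

Immediately after the $\ell$-edge, insert tests of these integers, from the innermost sharing outwards, stopping at the first nonzero one. If all of them vanish, run the *guard*: $X_t$, CHECK, $X_t$ for $t=y_1,y_2$. Then continue as before.

Call the resulting system $\mathcal S_1$. Let $\mathcal S(\mathbf p)$ be the system that Proposition 6 gives for it, and let $c'$ be the final tameness constant. Put $R=4c'n$ and
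$$\Omega_e(r)=\{p:\ |p|\le r,\ |f_e(p)|\le r\},\qquad \Omega_e=\Omega_e(R).$$
These sets are compact convex polytopes. A $100$-tame run of $\mathcal S_0$ with tame guards becomes a run in the sets $\Omega_e(R/4)$.

### Choice of constants

Below, $b$ denotes exponents depending only on $\mathcal S(\mathbf p)$. The letter $C$ denotes constants that may also depend on $K$ and $\rho$, but not on $n$. Both may change from line to line.

Choose $A$ much larger than all the exponents $b$, then $K$ much larger than $A$, and then $\rho$. Finally choose $n_0$ much larger than all the constants $C$, and than the times needed to choose an edge and to read CHECK. Put
$$\epsilon=\Lambda^{-A},\qquad\delta=\epsilon^{1/2}.$$

Our constants come from finitely many applications of the chain rule and Taylor's formula to explicit rational maps. They are therefore computable from the text of $\mathbf p$, without running it. By Kleene's recursion theorem, there is a program $\mathbf p$ that outputs its own system $\mathcal S(\mathbf p)$, the corresponding word CHECK, and the corresponding integer $n_0$. Writing $n_0$ into a counter takes at least $n_0$ steps, so $n\ge n_0$. Fix this $\mathbf p$, and let $\mathcal S=\mathcal S(\mathbf p)$.

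Each edge $e$ of $\mathcal S$ now determines a round, and hence a path $\Sigma(e)$ in $\mathcal S$ itself. Its length is at least 2 and at most $C\Lambda$. At most $Cn$ of its steps lie outside sweeps.

Let $p_\nu$ be the position at the start vertex when $s$ holds $\nu$ and all deviations vanish. Put
$$Z_\nu(\xi)=p_\nu+\Pi\xi/\Lambda.$$
The *ideal round* is $\Sigma(e)$ with $\Gamma^{-1}$ inserted after each CHECK. By construction, for $\xi\in\Omega_e(2R)$ it is tame and sends $Z_{e^-}(\xi)$ to $Z_{e^+}(f_e\xi)$.

## 5. Renormalization

A *perturbation* $g$ assigns to every bi-infinite path $\omega$ of $\mathcal S$ a map $g_\omega=f_{\omega_0}\circ(\mathrm{id}+v_\omega)$ on $\Omega_{\omega_0}$. An *orbit of $g$* is a path $\omega$ with points $p_i\in\Omega_{\omega_i}$ such that $p_{i+1}=g_{\mathrm{sh}^i\omega}(p_i)$, where $\mathrm{sh}$ is the shift.

Call $g$ *good* if:

- **(G1)** $v_\omega=u_{\omega_0}+\eta_\omega$, where $u$ is admissible with $\|u\|\le\Lambda^3\epsilon$, and $\|\eta_\omega\|_{C^3}\le\epsilon$.
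- **(G2)** $\|v_\omega-v_{\omega'}\|_{C^2}\le\epsilon^{2k+2}$ whenever $\omega$ and $\omega'$ agree on $[-k,k]$, for $k\ge0$.

Here $\|u\|$ is the sum of the $C^4(\Omega_e)$ norms of the pieces.

For a path $\omega$ with $\omega_0=e$, let $g^\Sigma_\omega$ be the composition of the maps of $g$ along the block $\Sigma(e)$ of the path $\Sigma(\omega)$.

**Proposition 7.** Let $g$ be good. Then $g^\Sigma_\omega$ is defined on $Z_{e^-}\Omega_e(3R/2)$, with intermediate points in the sets $\Omega(R/2)$. On $\Omega_e(3R/2)$ the map $Z_{e^+}^{-1}g_\omega^\Sigma Z_{e^-}$ is within $\Lambda^b\epsilon$ of $f_e$. There are maps $H_\nu$, within $\Lambda^b\epsilon$ of the identity in $C^4([-2R,2R]^d)$, such that
$$\hat g_\omega=H_{e^+}^{-1}Z_{e^+}^{-1}\,g^\Sigma_\omega\,Z_{e^-}H_{e^-}$$
is again good.

*Proof.* Let $P_j$ be $Z_{e^-}$ followed by the first $j$ steps of the ideal round. Let $v_j=u_j+\eta_j$ be the error at the next step.

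*The partial maps.* Write $P_j=Q_j\circ(\Lambda^{-1}\mu_j)$. Here $\mu_j$ is the identity unless $e$ is an inversion. In that case $\mu_j$ is the Möbius map, in the inverted coordinate, given by the completed steps of (5). The maps occurring during the sweeps are $\xi/(1+\tau\xi)$ and $-1/(1+\xi-\tau)$, with $0\le\tau\le1$ and $1/(2R)\le\xi\le2R$. So $|\mu_j|\le Cn$, and $Q_j$ is needed only on a ball of radius $Cn/\Lambda$ about $0$.

We claim that the derivatives up to order 5 of $\mu_j$ and $Q_j$, and the inverses of their differentials, are bounded by $Cn^{b_0}$ with $b_0$ *absolute*. The only exception is an extra factor $\Lambda$ in $(DQ_j)^{-1}$ during the at most $Cn$ steps of the routines $G^{\pm1}$.

For $\mu_j$ the claim is clear from the formulas. The map $Q_j$ is a composition of a prefix in $\mathcal S_1$ and a prefix of one path $\sigma(e')$. The first consists of translations, possibly a contraction of $y$ by at most $\Lambda$ and its partial undoing, and maps from a fixed finite set evaluated away from their poles. The second belongs to a fixed finite set. It acts on each counter that is not being transposed by a separate Möbius map, with input and output $O(n)$. Such a map has derivatives up to order 5, and reciprocal first derivative, bounded by $Cn^6$. All other coordinates stay bounded by $C$ throughout. This proves the claim.

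Put $Y_j=Q_j^*\eta_j$. Enlarging the absolute constant $b_0$ as needed, we get
$$\sum_j\|Y_j\|_{C^3}\le Cn^{b_0}\Lambda\epsilon.$$

*The contribution of $\eta$.* We have $P_j^*\eta_j=\mu_j^*[\Lambda Y_j(\cdot/\Lambda)]$. Split $Y_j$ into its quadratic Taylor polynomial at $0$ and a remainder. This gives $P_j^*\eta_j=\alpha_j+\beta_j$ with
$$\sum\|\alpha_j\|_{C^4}\le Cn^{b_0}\Lambda^2\epsilon,\qquad \sum\|\beta_j\|_{C^3}\le Cn^{b_0}\Lambda^{-1}\epsilon.\tag{6}$$
The first bound holds monomial by monomial. The exponent $b_0$ is independent of $d$, $q$ and $\mathbf p$. **We fix $q=b_0+1$.** The two sums in (6) are then at most $\Lambda^3\epsilon\cdot C/n$ and $\epsilon\cdot C/n$.

A monomial field of degree at most 2 involves at most three coordinates. Its pullback by $\mu_j$ lies in some $W_J$, and it lies in $W_J^\circ$ unless $e$ is labelled $S_x$ or $S_y$. So $\sum\alpha_j$ is admissible.

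For each $e$, let $\hat u_e$ be this sum for one chosen $\omega$ with $\omega_0=e$, or zero if there is none. Then $\|\hat u\|\le\Lambda^3\epsilon$. By (G2), any other choice of $\omega$ changes the sum by at most $\Lambda^b\epsilon^2$ in $C^4$.

*The contribution of $u$.* At the end of each CHECK in the ideal round we have $|x|\le Cn/\Lambda$, and $\phi$ vanishes to order $2K$. By the choice of $K$, the map $\Gamma$ is within $\epsilon^3$ of the identity in $C^5$ there.

By Proposition 6, $u$ induces on $\mathcal S_1$ a coboundary plus an error on the $\ell$-edge. The latter cancels by Lemma 4, because the ideal guard is the identity. The coboundary telescopes, apart from negligible terms at the insertions of $\Gamma^{-1}$. Thus
$$\sum_jP_j^*u_j=f_e^*\tilde h_{e^+}-\tilde h_{e^-}+O_{C^3}(\epsilon^2).\tag{7}$$
Here $\tilde h_\nu$ is the pullback by $Z_\nu$ of the field $h$ at the start vertex, so $\|\tilde h_\nu\|_{C^4}\le\Lambda^b\epsilon$. Put $H_\nu=\mathrm{id}+\tilde h_\nu$.

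*Composition.* The map $f_e^{-1}\hat g_\omega$ is a composition of the following near-identity maps:

- $H_{e^-}$ at the beginning, and $f_e^{-1}H_{e^+}^{-1}f_e$ at the end;
- the conjugates of $\Gamma$, one for each CHECK;
- the maps $P_j^{-1}(\mathrm{id}+v_j)P_j=\mathrm{id}+P_j^*v_j+O_{C^3}(\Lambda^b\epsilon^2)$.

Their $C^3$ distances to the identity sum to at most $\Lambda^b\epsilon$. This gives the assertions about domains and about closeness to $f_e$.

Write each factor as $\mathrm{id}+s_j+r_j$, where $s_j$ collects the terms $P_j^*u_j$, $\alpha_j$, and the linear terms in $\tilde h$. Then $\sum\|s_j\|_{C^4}\le\Lambda^b\epsilon$ and $\sum\|r_j\|_{C^3}\le C\epsilon/n$. The composition equals $\mathrm{id}+\sum(s_j+r_j)\circ\Theta_j$, where the partial compositions $\Theta_j$ are within $\Lambda^b\epsilon$ of the identity in $C^3$. The $C^4$ bound on $s_j$ lets us drop $\Theta_j$ from those terms at a cost of $\Lambda^b\epsilon^2$. By (7),
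$$\|f_e^{-1}\hat g_\omega-\mathrm{id}-\hat u_e\|_{C^3}\le\Lambda^b\epsilon^2+C\epsilon/n\le\epsilon.$$
This is (G1).

Suppose $\omega$ and $\omega'$ agree on $[-k,k]$. All rounds have the same first edge and the same last edge. Hence $\Sigma(\omega)$ and $\Sigma(\omega')$ agree within distance $k+1$ of every position in the central block. The two compositions therefore differ in $C^2$ by at most $\Lambda^b\epsilon^{2k+4}\le\epsilon^{2k+2}$. This is (G2). ∎

## 6. Every orbit is renormalizable

We must show that the rescaled deviations of an orbit lie in the sets $\Omega_e$. A priori they may be as large as $\Lambda$, and then CHECK is not negligible. However, CHECK corrupts only the data belonging to $x$ and $z$, and $\Pi$ turns these into the starred coordinates. This motivates the next definition.

A *rough orbit* is a bi-infinite path $(e_i)$ of $\mathcal S$ with points $|p_i|\le\Lambda$ such that:

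- **(R1)** Some $\tilde p_i$ in the domain of $f_{e_i}$ has the same safe coordinates as $p_i$, and the safe coordinates of $f_{e_i}(\tilde p_i)$ and $p_{i+1}$ differ by at most $\delta$.
- **(R2)** If $p_i\in\Omega_{e_i}$, then $|p_{i+1}-f_{e_i}(p_i)|\le\delta$.
- **(R3)** If $e_i$ is labelled $\ell$ and the buffers of $p_{i+1}$ have modulus at most 1, then the starred coordinates of $p_{i+1}$ are within $\delta$ of the buffers of $p_i$.

Every orbit of a good perturbation is rough.

**Proposition 8.** Every rough orbit decomposes uniquely into rounds $\Sigma(e'_k)$ along a path $(e'_k)$ of $\mathcal S$. All deviations at the start of a round are at most 1, and $p_i\in\Omega_{e_i}(R/2)$ for all $i$.

*Proof.* Call a quantity *negligible* if it is at most $\Lambda^b\delta$.

*Step 1: the simulations are respected.* An inversion of a safe coordinate has input at least $1/(2\Lambda)$. So along a path whose length is bounded in terms of $\mathcal S$, the accumulated errors in safe coordinates are negligible. The proofs of (S2) use only tests on safe coordinates, with margins comparable to $L$. They therefore apply to rough orbits, and we obtain a path of $\mathcal S_1$.

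By Proposition 6(3), each edge of this path acts on the safe coordinates as its label does, up to a negligible error. There are two exceptions: $\pi_{x^*}$ and $\pi_{z^*}$ may put an arbitrary value in $x$, and $\ell$ may put arbitrary values in the buffers.

*Step 2: the program is respected.* The counters are bounded by $\Lambda$. By the structure of the loops, the path visits the start vertex at least once every $\Lambda^b$ steps. Each counter is zero-tested in every round, and immediately before and after it is exchanged with $x$. So its deviation is at most $1/4$ plus a negligible amount, and every branch agrees with its integer content. Hence the orbit is a sequence of rounds $\Sigma(e_k')$, and $(e_k')$ is a path.

*Step 3: CHECK and the sweeps are accurate.* Apart from the initial and final transpositions, these routines act on $x$ by Möbius maps. All partial products, normalized to determinant $\pm1$, have norm at most $C\Lambda$. Such maps are $C\Lambda^2$-Lipschitz in the chordal metric. On $[-2\Lambda,2\Lambda]$ that metric agrees with the usual one up to a factor $C\Lambda^2$. So the errors in $x$ stay negligible, with an exponent independent of $K$. The target of CHECK receives only additive increments.

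Thus, up to negligible errors, each CHECK requires $|x|<\rho$ and adds $\phi(x)$ to $z$.

*Step 4: each CHECK is passed with room to spare.* The routine $X_z$ occurs in every round. Consider the time between the central transpositions of two consecutive occurrences. The value placed in $z$ by the first has just been checked. The value removed from $z$ by the second is checked at once. So both have modulus at most $\rho$, up to negligible errors.

In between, $z$ changes only by the nonnegative increments $\phi(x)$. Each increment is therefore less than $3\rho$. Since $\phi(\rho/2)>3\rho$, we conclude that
$$|x|\le\rho/2\ \text{ at every CHECK},\qquad |z|\le2\rho\ \text{ before and after it}.\tag{8}$$
A sweep lies between two CHECKs, and $N(x)\le x$ for $x>-1$. Hence $|x|\le\rho$ between the applications of $N$ in any sweep.

*Step 5: the starred coordinates are small once in each round.* Consider the first crossing of an $\ell$-edge of $\mathcal S$ in a round. It follows the inspection. By (8) and Proposition 6(3), all safe deviations just before it are at most $2\rho$, up to negligible errors and the prescribed addresses.

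The new values of the buffers are checked by the guard before any further exchange with a starred coordinate. So they are at most $\rho$, and (R3) applies. Just after this crossing, *all* deviations are therefore at most $3\rho$.

*Step 6: propagation.* Follow the orbit from this crossing to the corresponding crossing in the next round. The prescribed routines permute the deviations, perform one operation, and run CHECKs and sweeps. The CHECKs and sweeps are tame by Step 4. The other routines, started with deviations at most $3\rho$, are tame and leave deviations at most $10\rho$.

Proceed by induction along the path. As long as the orbit has followed the prescribed run up to negligible errors, its next step is negligibly close to a step in $\Omega(R/4)$. So it lies in $\Omega(R/2)$, and (R2) controls all coordinates for one more step. This proves the remaining assertions. ∎

**Proposition 9.** A good perturbation has no periodic orbit. It has arbitrarily long orbit segments in the sets $\Omega(R/2)$.

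*Proof.* Take an orbit of a good $g$, and decompose it by Proposition 8. Write the position at the start of the $k$-th round as $Z_\nu(\xi_k)$, where $\nu$ is the initial vertex of $e_k'$. We claim that $(e_k',\xi_k)$ is a rough orbit.

We have $|\xi_k|\le\Lambda$ by Proposition 8, and (R2) follows from Proposition 7.

For (R1), note that the given orbit has errors at most $\Lambda^b\epsilon$ in all coordinates. By the estimates in Steps 1 and 3, each routine acts as prescribed up to $\Lambda^b\epsilon\ll\delta/\Lambda$. The only departures from the ideal round are the increments $\phi(x)$. These go to whichever datum occupies $z$ at the time. That is the datum of $z$ itself, or that of $x$ while $z$ is being inspected or operated on. After applying $\Pi$, these are the starred coordinates.

In an operation that exchanges these data with others, every increment occurs before the datum leaves $z$ or after the new datum arrives. The earlier increments are absorbed in the choice of $\tilde p$. The later ones affect only a starred coordinate of the output. For an inversion of a safe coordinate, Steps 3 and 4 show that the sweeps cross no pole, so the input is positive by (5). This proves (R1).

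For (R3), the operation is $X_{y_1}X_{y_2}X_zX_{y_2}$. The final $x$ is the old $y_1$. The final $z$ is the old $y_2$, plus $\phi$ evaluated at the new $y_2$. If the rescaled new buffers are at most 1, this last term is at most $\phi(1/\Lambda)\ll\delta/\Lambda$. This proves the claim.

Now apply Proposition 8 to $(e_k',\xi_k)$. It gives $\xi_k\in\Omega_{e_k'}(R/2)$. So the points $H_\nu^{-1}\xi_k$ form an orbit of the good perturbation $\hat g$. If the original orbit is periodic, then by uniqueness of the decomposition the new one is periodic, with at most half the period. Infinite descent excludes periodic orbits.

For the second assertion, renormalize $j$ times and take a single step of the resulting perturbation. This is possible because the graph has cycles. Applying Proposition 7 $j$ times expands it into an orbit segment of $g$ of length at least $2^j$ in the sets $\Omega(R/2)$. ∎

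## 7. Proof of Theorem 1

Put $m_0=d+3$, and let $m=\dim M\ge m_0$.

### The diffeomorphism

In $\mathbb R^{m-d-1}$ take an affine horseshoe with transition graph $\mathcal S$. It has a cube for each vertex and, for each edge $e$, an affine map $A_e$ carrying a thin slab in the cube of $e^-$ across the cube of $e^+$. The slabs are disjoint, their images are disjoint, and the invariant set lies in their interiors. Each $A_e$ expands the first coordinate by $\lambda$ and contracts the others by $\lambda^{-1}$. Take $\lambda\ge2\epsilon^{-6}$, and large compared with the derivatives of the fiber maps and their inverses.

Let $\mathcal D$ be the union of the sets $(\text{slab of }e)\times\Omega_e$. Choose the signs in $A_e$ so that each $A_e\times f_e$ preserves orientation. By the disc theorem, these maps extend from a neighborhood of $\mathcal D$ to a diffeomorphism $f$ of $S^{m-1}$ isotopic to the identity. By Proposition 8, the maximal invariant set $\mathcal K$ of $f$ in $\mathcal D$ lies in the interior of $\mathcal D$.

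Choose a smooth function $\chi\ge0$ on $S^{m-1}$ that vanishes near $\mathcal K$ and equals 2 outside $\mathcal D$. Choose an increasing diffeomorphism $\tau$ of $\mathbb R$ such that

- $\tau(t)=\lambda t$ for $|t|\le2t_0$, for some small $t_0>0$;
- $\tau(t)<t$ on $(-1,0)$;
- $\tau(t)>t$ outside $[-1,0]$.

On $Y=S^{m-1}\times[-2,1]$ put
$$\Phi(p,t)=\big(f(p),\ \tau(t)+\chi(p)\big).$$
Using the isotopy of $f$, extend $\Phi$ to a compactly supported diffeomorphism of $S^{m-1}\times\mathbb R$, isotopic to the identity with compact support. Embed this cylinder as a shell in a ball of $M$, and extend by the identity. Put $U=\operatorname{int}\mathcal D\times(-t_0,t_0)$.

### Periodic orbits that meet $U$ stay in $U$

Each boundary sphere of $Y$ separates $M$, and $\Phi$ moves it strictly in the direction of increasing $t$. The same holds for any $C^0$-close diffeomorphism $\Phi'$. So a periodic orbit of $\Phi'$ that meets $U$ stays in $Y$.

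A full orbit of $\Phi$ in $Y$ satisfies $t_{i+1}\ge\tau(t_i)$, which forces $t_i\in[-1,0]$ for all $i$. Then $\chi\le1$ along the orbit, so it lies in $\mathcal K\times[-1,0]$. By compactness, the full orbits of $\Phi'$ in $Y$ lie near this set, where $\chi=0$. Along them the condition $|t|\ge t_0$ is preserved forwards in time. Hence a periodic orbit that meets $U$ stays in $U$.

### Reduction to a good perturbation

Let $\Phi'$ be $C^3$-close to $\Phi$. Write $\zeta$ for the horseshoe coordinates together with $t$, and $p$ for the coordinates of $\mathbb R^d$. Extend each $f_e$ from a neighborhood of $\Omega_e$ to a diffeomorphism of $\mathbb R^d$ which, with its inverse, has bounded derivatives. These extensions are fixed before $\lambda$ is chosen. Cutting off $\Phi'-\Phi$ gives, for each edge, a global map $\Phi'_e$. It is $C^3$-close to the product of a hyperbolic affine map in $\zeta$ with $f_e$.

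We use the center manifold theorem for sequences of maps, a form of the $C^r$ persistence theorem for normally hyperbolic laminations [HPS]. For large $\lambda$ it says the following. For each path $\omega$, the points whose $\zeta$-coordinate stays bounded in both time directions under the sequence $(\Phi'_{\omega_i})$ form a $C^3$ graph $\zeta=\zeta_\omega(p)$. As $\Phi'\to\Phi$ in $C^3$, these graphs converge in $C^3$ to the unperturbed constant graphs, uniformly in $\omega$.

Let $g_\omega=f_{\omega_0}\circ(\mathrm{id}+v_\omega)$ be the induced maps between the graphs, written in the coordinate $p$. Then $\sup_\omega\|v_\omega\|_{C^3}\to0$. So (G1) holds with $u=0$.

Suppose $\omega$ and $\omega'$ agree on $[-k,k]$, and compare the points of the two graphs over the same $p$. Their difference lies in the unstable cone or in the stable cone. It therefore grows by a factor at least $\lambda/2$ for $k$ steps, forwards or backwards, while its $\zeta$-component stays bounded. Hence $\|v_\omega-v_{\omega'}\|_{C^0}\le C(2/\lambda)^k$. The interpolation inequality $\|\cdot\|_{C^2}\le C\|\cdot\|_{C^0}^{1/3}\|\cdot\|_{C^3}^{2/3}$ gives
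$$\|v_\omega-v_{\omega'}\|_{C^2}\le o(1)\,\epsilon^{2k},$$
where $o(1)\to0$ as $\Phi'\to\Phi$, uniformly in $k$. So (G2) holds, and $g$ is good for all $\Phi'$ in a $C^3$-neighborhood $\mathcal U$ of $\Phi$.

### Conclusion

Let $\Phi'\in\mathcal U$. A periodic orbit of $\Phi'$ that meets $U$ stays in $U$. It therefore lies on the graphs and gives a periodic orbit of $g$. By Proposition 9 there is none.

The arbitrarily long orbit segments of Proposition 9 lift to orbit segments of $\Phi'$ in a fixed compact subset of $U$. A limit of their midpoints has its entire orbit in that subset. So $\Phi'$ has a nonempty compact invariant set in $U$. ∎
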